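# Degenerations of Hitchin's metric and the geometry of open de Rham spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit of the hyperkähler metric on moduli spaces of tame and wild Higgs bundles, in any rank and genus, as the curve becomes nodal. After rescaling by the length of the necks, the metric converges smoothly to the metric on a moduli space of solutions of Nahm's equations on the dual graph. Thus Kronheimer's metric on $T^*\mathrm{GL}_n(\mathbb C)$ bubbles off Hitchin's moduli spaces, and the metrics of Hausel, Wong and Wyss on open de Rham spaces are limits of the metrics of Biquard and Boalch on wild character varieties. We also find the exact order of volume growth of open de Rham spaces in every dimension. Of the seven four-dimensional examples that were expected to be ALF, two have cubic growth and five are ALE.

## 1 Introduction

Among the meromorphic connections on $\mathbb P^1$ with given formal types, those on the trivial bundle form an open subset $\mathcal M^*$ of the moduli space $\mathcal M$. Boalch [Bo1], [Bo2, §3.1] views $\mathcal M^*$ as an additive approximation to $\mathcal M$. Hausel, Wong and Wyss [HWW] studied the arithmetic and the metrics of this *open de Rham space*. In cohomology, the purity conjecture says what "approximation" should mean. For the metrics no such statement was available in the presence of irregular poles. We begin by recalling these metrics.

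### 1.1 Metrics on open de Rham spaces

Let $G=\mathrm{GL}_n(\mathbb C)$, $n\ge2$, with diagonal torus $T$. Fix non-scalar semisimple orbits $\mathcal O_1,\dots,\mathcal O_k\subset\mathfrak{gl}_n$. Fix also $s\ge1$ diagonal formal types $C^i$ of order $r_i+1\ge2$, with regular leading coefficient and residue $C^i_1$. Assume that these data are generic [HWW, §3.1]. Then
$$\mathcal M^*=\Big\{(A_j,Y^i)\in\prod\mathcal O_j\times\prod\mathcal O(C^i):\ \sum A_j+\sum\operatorname{Res}Y^i=0\Big\}\Big/G$$
is a smooth connected affine variety, and $G/\mathbb C^*$ acts freely [HWW, §§3.1, 5.1]. We write $2N$ for its complex dimension and assume $N>0$. In [HWW, §7.3] it is presented as a hyperkähler quotient
$$\mathcal M^*=\Big(\prod_j\mathcal O_j\times\prod_i(T^*G\times V_i)\Big)/\!/\!/\big(\mathrm U(n)\times \mathrm U(1)^{ns}\big).\tag{1.1.1}$$
Here $V_i$ is the flat symplectic $T$-module containing each root $r_i-1$ times (see also [Bo1, §2], [HY]), and the other factors carry the metrics defined by Nahm's equations. The quotient metric is complete. It depends on the lengths $\ell_i$ of the Nahm intervals, which equal $1$ in [HWW], and on real moment map parameters.

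The space $\mathcal M$ has its own complete hyperkähler metric [BB], which does not restrict to this one. So the first question is whether the two metrics are related at all. The second concerns the geometry at infinity. In [HWW] the metrics (1.1.1) are expected to be ALF in dimension four and to behave analogously in higher dimensions.

### 1.2 Degenerations of Hitchin's metric

Heller, Heller and Meneses [HHM] and Fredrickson and Yae [FY] obtained the metrics on hyperpolygon spaces as limits of Hitchin metrics for rank two parabolic Higgs bundles on a fixed punctured sphere; see also [Un]. These limits are quiver varieties. The factors $T^*G$ in (1.1.1) require a different mechanism, and we shall see that they come from degenerating the curve.

Swoboda [Sw] glued rank two solutions of Hitchin's equations across nodes, and proposed studying the metric under such degenerations. Physics suggests that Nahm's equations on a graph should appear, and with them ALF spaces [SW], [BTX]. Nahm moduli spaces on graphs are studied in their own right by Maiza [Ma]. The use of $T^*G$ to produce metrics of Taub–NUT type goes back to Dancer [Da]; see also [Ha]. For the asymptotic geometry of Taub–NUT deformations by abelian groups see [Mi], [Ro].

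### 1.3 Main results and layout of the paper

Take a punctured nodal curve with dual graph $\Gamma$, and give each edge $e$ a length $\ell_e>0$. Opening the nodes by $zz'=e^{-\ell_e/\epsilon}$ gives a smooth curve $X_\epsilon$. On each component of the normalization fix a harmonic bundle, possibly reducible. It may be any semisimple local system with semisimple local monodromies, or an irregular connection $d-dQ$ on a rational component. Perturb the residues and weights at the punctures by terms $\epsilon\tau_j$. Let $\mathcal M_\epsilon$ be the resulting Hitchin moduli space of $X_\epsilon$, with metric $\mathsf g_\epsilon$ and holomorphic symplectic form $\Omega_\epsilon$.

To the same data we attach in Section 3 a hyperkähler quotient
$$\mathcal N=\Big(\prod_{\text{vertices}}V_v\times\prod_{\text{edges}}T^*L_e\times\prod_{\text{punctures}}\mathcal O_j\Big)/\!/\!/\prod_vK_v .$$
Here $K_v$ and $V_v$ are the unitary automorphisms and the infinitesimal deformations of the harmonic bundle at $v$, and $L_e$ is the centralizer of the monodromy around the node $e$. Let $(\mathcal N^{\rm reg},\mathsf g,\Omega)$ be the locus where the stabilizer consists of scalars.

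**Theorem 1.3.1.** *Let $U\subset\mathcal N^{\rm reg}$ be open and relatively compact. For small $\epsilon$ there are open embeddings $f_\epsilon:U\to\mathcal M_\epsilon$ such that*
$$\epsilon^{-1}f_\epsilon^*\mathsf g_\epsilon\to\mathsf g,\qquad \epsilon^{-1}f_\epsilon^*\Omega_\epsilon\to\Omega$$
*in $C^\infty$. The error in $C^0$ is $O(\sqrt\epsilon)$. If $\mathcal N=\mathcal N^{\rm reg}$, then each component of $\mathcal N$ is a smooth pointed Cheeger–Gromov limit of $(\mathcal M_\epsilon,\epsilon^{-1}\mathsf g_\epsilon)$.*

The theorem describes Hitchin's metric near every irreducible local system that is semisimple on the pieces and on their boundary curves, for instance near every irreducible unitary one (Remark 4.6.1). It also answers the first question.

**Corollary 1.3.2.** *In every rank and for all pole orders, the metrics (1.1.1) are smooth pointed limits of rescaled Biquard–Boalch metrics on wild character varieties of $\mathbb P^1$ with the same rank and pole orders. The limit is taken by scaling the residues and weights by $\epsilon$, replacing the $i$th irregular type $Q_i(1/z)$ by $Q_i(e^{-\ell_i/\epsilon}/z)$, and dividing the metric by $\epsilon$.*

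For example, the $D_2$ ALF space [HWW, §7.3] is a limit of Painlevé III Hitchin spaces. For closed curves we get the following.

**Corollary 1.3.3.** *Let curves of genus $p\ge2$ degenerate by $zz'=q$, $q\to0^+$, at one non-separating node. Multiply Hitchin's metric on the moduli space of stable Higgs bundles of rank $n$ and degree prime to $n$ by $\log(1/q)$. For suitable base points these metrics converge to the product of flat $\mathbb H^{(p-2)n^2+1}$ with Kronheimer's metric on $T^*G$. In particular, the supremum of the curvature of Hitchin's metric is at least $c\log(1/q)$, with $c>0$.*

For the second question, let $\kappa$ be the dimension of the image of the map which sends a point of $\mathcal M^*$ to the characteristic polynomials of $\operatorname{Res}Y^1,\dots,\operatorname{Res}Y^s$.

**Theorem 1.3.4.** *Give $\mathcal M^*$ the metric (1.1.1), with any lengths $\ell_i$ and with real parameters zero. Then, for $R\ge1$,*
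$$C^{-1}R^{4N-\kappa}\le\operatorname{vol}B(o,R)\le CR^{4N-\kappa}.$$
*We have $\kappa=s(n-1)$ if $s\ge2$ and $k+s\ge3$, and $\kappa=n-1$ if $(k,s)=(0,2)$. If $s=1$, then $\kappa$ is the dimension of the set of spectra of the sums $A_1+\dots+A_k$, and it vanishes exactly when $k\le1$.*

Consider the seven surfaces of [HWW, §6.4.2]. Those of types $C_2^{(1)}$ and $A_5^{(2)}$ have $\kappa=1$, hence the cubic growth of an ALF space. The other five have $\kappa=0$. Being Ricci-flat four-manifolds of Euclidean volume growth, they are ALE [CN], [BKN], so for them the expectation fails. When $\kappa>0$ we determine only the volume growth; we prove no curvature decay.

Sections 2 and 3 set up the moduli spaces. Section 4 proves Theorem 1.3.1 and its corollaries. There we control the harmonic metric in $C^0$, by an argument in the style of Simpson [Si]. Test forms then bound Hitchin's metric from above, and the holomorphic symplectic form turns this into a bound from below. Section 5 proves Theorem 1.3.4.

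## 2 Preliminaries

### 2.1 Conventions

For endomorphisms of a Hermitian space put $\langle a,b\rangle=\operatorname{Re}\operatorname{tr}(ab^*)$ and $a^+=(a+a^*)/2$. Gauge transformations act by $\gamma\cdot D=\gamma D\gamma^{-1}$. For endomorphism-valued $1$-forms on a Riemann surface put
$$\|a\|^2=\frac1{2\pi}\int|a|^2,\qquad \Omega(a,b)=\frac1{2\pi}\int\operatorname{tr}(a\wedge b).$$
Then $|\Omega(a,b)|\le\|a\|\|b\|$, with equality for $b=\star a^*$. All our hyperkähler manifolds inherit this normalization, so their tangent vectors satisfy
$$|v|=\max_{|w|=1}|\Omega(v,w)|.\tag{2.1.1}$$

At a puncture we write the local coordinate as $z=e^{-(t+i\theta)}$, defined for $t\ge-1$. The set $t>0$ is an *end*, and we use conformal metrics equal to $dt^2+d\theta^2$ there. Each end will be either tame or wild. A section or form is *rapidly decreasing* if it is $O(e^{-Mt})$ for every $M$. It *decays* if it is $O(e^{-\delta t})$ for some $\delta>0$ and its off-diagonal part is rapidly decreasing on wild ends. Such bounds are meant in local Hölder norms of a fixed high order.

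### 2.2 Harmonic metrics

A Hermitian metric $H$ splits a connection as $D=\nabla+\Psi$, with $\nabla$ unitary and $\Psi$ Hermitian. The *tension* is $\Theta(D,H)=\nabla^*\Psi$. Hitchin's equations say that $D$ is flat and that $H$ is *harmonic*, meaning $\Theta=0$. For compactly supported Hermitian $\zeta$ we have $\int\langle\Theta,\zeta\rangle=\int\langle\Psi,D\zeta\rangle$. Hence, for all Hermitian $\zeta$,
$$\langle\Theta(D+c,H),\zeta\rangle=\langle\Theta(D,H)+D^*c,\zeta\rangle+\tfrac12\langle[c,\zeta],c\rangle.\tag{2.2.1}$$

On each end of a punctured compact surface $X$ fix a diagonal model $d-dQ_j+A_jdt+B_jd\theta$ with $A_j$ real. Here $Q_j=0$ on a tame end. On a wild end $Q_j$ has a pole of order $r_j$ with regular leading coefficient. Let $Z_j$ be the group of bounded automorphisms of the model. Call $(D,H)$ *admissible* if $H-1$ and the difference between $D$ and the model decay. Admissible pairs lie in the weighted spaces of [BB, §2] for small weights. We use the following results.

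**Theorem 2.2.2** (Biquard–Boalch [BB, §§5, 6, 9]).

(a) *The irreducible solutions form a hyperkähler manifold. Its tangent spaces are the spaces of $L^2$ harmonic $1$-forms, with $\|\cdot\|$ and $\Omega$ as above. Its complex dimension is*
$$(2\operatorname{genus}X-2)n^2+2+\sum_j\big(n^2-\dim Z_j+r_jn(n-1)\big).$$

(b) *Let $(D,H)$ be admissible and flat, with $\int\operatorname{tr}\Theta=0$. Suppose that the orthogonal projection $\pi$ onto each non-zero proper $D$-invariant subbundle satisfies*
$$-\int\langle\Theta,\pi\rangle-\tfrac12\int|D\pi|^2<0.$$
*Then $D$ has a harmonic metric $He^{2\xi}$ with $\xi$ bounded, and defines a point of the moduli space.*

By the implicit function theorem this point depends smoothly on $D$. The tangent vector defined by a flat deformation $\dot D$ is its harmonic projection. So its norm is at most $\|\dot D+D\zeta\|$ for any compactly supported $\zeta$, and $\Omega$ can be computed on any such representatives.

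### 2.3 Nahm's equations

Let $L\supset T$ be a Levi subgroup of $G$. For $\mathfrak l$-valued functions $\alpha,\beta$ of a real variable $x$, Nahm's equations read
$$\beta'+[\alpha,\beta]=0,\qquad(\alpha+\alpha^*)'+[\alpha,\alpha^*]+[\beta,\beta^*]=0.\tag{2.3.1}$$
Let $\gamma$ solve $\gamma'=-\alpha\gamma$, $\gamma(0)=1$. We divide by unitary gauge transformations that are trivial at the finite endpoints.

On $[0,\ell]$ the moduli space is $T^*L$, with coordinates $g=\gamma(\ell)$ and $\beta(0)$ [Kr1]. For the half-line, fix diagonal matrices $\tau=(\tau^{\mathbb R},\tau^{\mathbb C})$ with $\tau^{\mathbb R}$ real and $Z_L(\tau^{\mathbb C})\subset Z_L(\tau^{\mathbb R})$. The solutions converging exponentially to $\tau$ form the $L$-orbit $\mathcal O$ of $\tau^{\mathbb C}$, with coordinate $\beta(0)$ [Kr2], [Bi], [Ko].

Both spaces are complete hyperkähler manifolds. On horizontal tangent vectors, which decay exponentially on the half-line,
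$$\mathsf g=\int(|\dot\alpha|^2+|\dot\beta|^2)\,dx,\qquad\Omega=\int\operatorname{tr}(\dot\alpha_1\dot\beta_2-\dot\beta_1\dot\alpha_2)\,dx.$$
The group $L\cap \mathrm U(n)$ acts at each finite endpoint. Up to sign, its moment map is the value of $(\alpha^+,\beta)$ there [DS], [HWW, §7.4].

If $B$ is diagonal and commutes with $L$, then the connection
$$d+B\,d\theta+\epsilon\big(\alpha(\epsilon t)\,dt+\beta(\epsilon t)\,d\theta\big)\tag{2.3.2}$$
and the metric $H=1$ solve Hitchin's equations exactly when (2.3.1) holds.

## 3 Graphs of harmonic bundles

### 3.1 The data

Let $\Gamma$ be a finite connected graph with vertices $v$, edges $e$ of length $\ell_e$, and legs $j$. A leg counts as a half-edge. For each $v$ let $X_v$ be a connected punctured compact Riemann surface with one end for each half-edge $h$ at $v$. Its *core* is the complement of the ends. Let $(D_v,H_v)$ be a rank $n$ solution of Hitchin's equations on $X_v$, of one of two kinds.

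*Tame vertices.* On each end there is a frame in which $D_v=d+B_hd\theta$ and $H_v-1$ decays. Here $B_h$ is diagonal, and no two of its entries differ by a non-zero element of $i\mathbb Z$. Put $L_h=Z_G(B_h)$. By [BB], every semisimple local system with semisimple local monodromies arises in this way.

*Wild vertices.* Here $X_v=\mathbb C^*$ with coordinate $u$, $D_v=d-dQ$ and $H_v=1$. The diagonal polynomial $Q$ has degree $r_v\ge1$, regular leading coefficient, and $Q(0)=0$. The end at $0$ is tame; in the frame $e^Q$ it has $B_h=0$ and $L_h=G$. The end at $\infty$ is wild and corresponds to a leg, with $L_h=T$.

For each edge $e=\{h,h'\}$ we require $B_{h'}=-B_h$, and put $L_e=L_h$. For each leg we fix $\tau_j$ as in §2.3, for the group $L_j$.

The surface $X_\epsilon$ is obtained by gluing, for each edge, along $t+t'=\ell_e/\epsilon$, $\theta'=-\theta$. We glue the bundles by means of the frames. Let $\mathcal M_\epsilon$ be the moduli space on $X_\epsilon$ with models $D_v+\epsilon(\tau_j^{\mathbb R}dt+\tau_j^{\mathbb C}d\theta)$ on the legs.

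### 3.2 Linear theory at a vertex

Let $\mathfrak g_v$ be the algebra of bounded $D_v$-parallel endomorphisms. Its elements are constant and $\mathfrak l_h$-valued on each end. It contains all parallel endomorphisms if $v$ is tame, and equals $\mathfrak t$ if $v$ is wild. Let $V_v$ be the space of $L^2$ endomorphism-valued $1$-forms with $D_va=D_v^*a=0$. It is quaternionic under $a\mapsto\star a^*$. A section is *asymptotically constant* if on each end it is the sum of an element of $\mathfrak l_h$ and a decaying term. We put $r_v=0$ at tame vertices.

**Lemma 3.2.1.**

(a) *The algebra $\mathfrak g_v$ is closed under adjoints. If $\phi$ is Hermitian, decaying and orthogonal to $\mathfrak g_v$, then $D_v^*D_v\xi=\phi$ has an asymptotically constant Hermitian solution.*

(b) *The elements of $V_v$ decay, and*
$$\dim V_v=2\dim\mathfrak g_v+(2\operatorname{genus}X_v-2)n^2+\sum_h(n^2-\dim\mathfrak l_h)+r_vn(n-1).$$

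(c) *At a wild vertex, let $w$ range over the off-diagonal forms $\sum_{j=0}^{r_v-2}w_ju^jdu$. The relation $a=w+D_vf$, with $f$ smooth on $\mathbb C$ and of polynomial growth, defines an isomorphism $w\mapsto a$ onto $V_v$.*

*Proof.* Since $H_v$ is harmonic, $D_v^*D_v=\nabla^*\nabla+(\operatorname{ad}\Psi)^*\operatorname{ad}\Psi$. This operator commutes with taking adjoints.

At a tame vertex we use the standard theory of cylindrical ends [APS], [LM]. The operator $D_v^*D_v$, from asymptotically constant to decaying sections, has index zero. Integration by parts shows that its kernel is $\mathfrak g_v$ and that its image is orthogonal to $\mathfrak g_v$. This gives (a). The space $V_v$ is the image of $H^1_c$ in $H^1$ of the local system of endomorphisms, which gives (b).

At a wild vertex the matrix entries decouple. On diagonal entries we have the ordinary Laplacian of $\mathbb P^1$. On an off-diagonal entry $D_v=d-dq$ with $\deg q=r_v$. After a unitary change of gauge, the Laplacian on $\mathbb C$ is $-\Delta+|q'|^2$ on functions and $-\Delta+|q'|^2+O(|q''|)$ on $1$-forms. Both potentials have a positive lower bound outside a compact set. So the first operator is invertible. By the maximum principle, a solution of polynomial growth is rapidly decreasing whenever the right-hand side is. This gives (a) and the decay in (b).

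For (c), the equation $D_vf=w$ has a formal solution in powers of $u^{-1}$. Borel's lemma therefore makes $w$ cohomologous to a rapidly decreasing form, whose harmonic projection is $a$. If $a=0$, then $f$ is holomorphic, hence a polynomial, and comparing degrees gives $w=0$.

Conversely, given $a$, solve $\bar\partial f=a^{0,1}$ by the Cauchy transform. Then $a-D_vf$ is a polynomial form. Modulo $D_v\mathbb C[u]$ it reduces to one of degree at most $r_v-2$. Finally, a harmonic form with a primitive of polynomial growth vanishes, by integration by parts. This proves (c) and the dimension formula. ∎

### 3.3 The Nahm space

Let $G_v$ be the group of units of $\mathfrak g_v$ and $K_v$ its unitary subgroup. The group $K=\prod K_v$ acts on
$$\mathcal P=\prod_vV_v\times\prod_eT^*L_e\times\prod_j\mathcal O_j,$$
where $T^*L_e$ is defined by an interval of length $\ell_e$. Write $(\alpha_h,\beta_h)$ for the Nahm data as seen from the half-edge $h$. Thus $(\alpha_{h'},\beta_{h'})(x)=-(\alpha_h,\beta_h)(\ell_e-x)$ on an edge. On a wild leg $\mathcal O_j$ is a point, and we take the data to be the constant $\tau_j$. The moment map equations at $v$ are
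$$\frac1{2\pi}\int_{X_v}\operatorname{tr}(\zeta\,a_v\wedge a_v)+\sum_h\operatorname{tr}\big(\zeta\beta_h(0)\big)=0\qquad(\zeta\in\mathfrak g_v),\tag{3.3.1}$$
$$\frac1{4\pi}\int_{X_v}\langle[a_v,\zeta],a_v\rangle-\sum_h\langle\zeta,\alpha_h(0)\rangle=0\qquad(\zeta=\zeta^*\in\mathfrak g_v).\tag{3.3.2}$$

**Definition 3.3.3.** The *Nahm space* $\mathcal N$ is the quotient by $K$ of the solution set of (3.3.1) and (3.3.2). The locus with stabilizer $\mathrm U(1)$ is the hyperkähler manifold $\mathcal N^{\rm reg}$.

Its complex dimension is $\dim\mathcal P-2\sum\dim\mathfrak g_v+2$. By Lemma 3.2.1(b) and Theorem 2.2.2(a), for small $\epsilon$,
$$\dim\mathcal N^{\rm reg}=\dim\mathcal M_\epsilon.\tag{3.3.4}$$

## 4 Convergence of the metrics

Put $\eta=\sqrt\epsilon$. All constants in this section are uniform over $U$ and independent of $\epsilon$. We may enlarge $U$ slightly when needed.

### 4.1 Flat connections

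**Lemma 4.1.1.** *For $(a,b)$ near $0$ in $V_v\times\prod_h\mathfrak l_h$ there is a holomorphic $K_v$-equivariant family of $1$-forms $c(a,b)$ on $X_v$, with $c(0,0)=0$ and the following properties.*

(a) *On a tame end $c=b_hd\theta$. On a wild end $c-\Lambda\,d\theta$ is rapidly decreasing, for some $\Lambda(a,b)\in\mathfrak t$.*

(b) *The linear term of $c(a,0)$ is $a^\sharp=a+D_vf_a$, with $f_a$ asymptotically constant.*

(c) *If*
$$m_v(a,b)(\zeta):=\frac1{2\pi}\int\operatorname{tr}(\zeta\,c\wedge c)+\sum_h\operatorname{tr}(\zeta b_h)$$
*vanishes for all $\zeta\in\mathfrak g_v$, then $D_v+c$ is flat, and $\Lambda=b_h$ on a wild end.*

*Proof.* Let $v$ be tame. On each end $a$ has a decaying primitive, found by integrating from $t=\infty$. Cutting it off in $-1\le t\le0$ gives $f_a$ such that $a^\sharp$ vanishes on the ends. With the same cut-off function $\chi_0$ put $c_0=a^\sharp+\sum\chi_0b_hd\theta$.

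Fix a real $2$-form $\varpi$ of integral $1$ supported in the core. The group $H^2_c$ of the local system of endomorphisms is dual to $\mathfrak g_v$. So a partition of unity, the Poincaré lemma and averaging over $K_v$ give a bounded equivariant operator $P$ on forms supported in the core, with
$$D_vP\omega=\omega-\Pi(\omega)\varpi .$$
Here $\Pi(\omega)\in\mathfrak g_v$ is defined by $\operatorname{tr}(\zeta\,\Pi(\omega))=\int\operatorname{tr}(\zeta\omega)$. Solve $c=c_0-P(D_vc_0+c\wedge c)$ by the implicit function theorem; note that $c\wedge c$ vanishes on the ends. The curvature of $D_v+c$ is $\Pi(D_vc_0+c\wedge c)\varpi$, which vanishes when $m_v$ does.

Let $v$ be wild, and let $w$ correspond to $a$ as in Lemma 3.2.1(c). Consider
$$d-dQ+w+w'+ib_0\,du/u,\tag{4.1.2}$$
where $w'$ is a diagonal polynomial form of degree at most $r_v-2$. Since the leading coefficient is regular, we can diagonalize at $\infty$ order by order. There is a unique $w'=O(|w|^2)$ for which the result is $d-dQ-i\Lambda\,du/u$ with $\Lambda\in\mathfrak t$. The coefficients of the formal gauge transformation are polynomials in $(w,b_0)$. By Borel's lemma it is the expansion of a smooth one that is holomorphic in these parameters.

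Near $0$, since $b_0$ is small, a unique holomorphic gauge transformation equal to $1$ at $0$ takes (4.1.2) to $d+ib_0du/u$. On both ends we then remove the $dt$ part of the residue term by a power of $|u|$. In the frames of §3.1 these gauge transformations are close to $1$ on $-1\le t\le0$, and we cut them off there. This defines a flat connection $D_v+c$ satisfying (a).

The linear term of $c(a,0)$ is rapidly decreasing at $\infty$ and equals $a+D_vf_a$, with $f_a$ off-diagonal, smooth and of polynomial growth. So $f_a$ is rapidly decreasing, which gives (b). Stokes' theorem gives $m_v(\zeta)=\operatorname{tr}\zeta(b_\infty-\Lambda)$, which is (c). ∎

The maps $m_{v,\eta}=\eta^{-2}m_v(\eta a_v,\eta^2\beta_h(0))$ are holomorphic in $\eta$ and in the point of $\mathcal P$. At $\eta=0$ they give (3.3.1), by (b) and Stokes' theorem. The sum $\sum_vm_{v,\eta}(1)$ is the constant $\sum_j\operatorname{tr}\tau_j^{\mathbb C}$, which vanishes since $\mathcal N\ne\emptyset$.

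Over $\mathcal N^{\rm reg}$ the moment map of $K/\mathrm U(1)$ is a submersion. So, moving in normal directions, we can deform the solution set over $U$ into the solution set of $m_{v,\eta}=0$ and (3.3.2). This gives equivariant embeddings $y\mapsto y_\eta$, smooth in $\eta$. The deformed quotient is a Kähler quotient of $\{m_{v,\eta}=0\}$. It therefore gives complex structures $J_\eta$ on $U$ that depend smoothly on $\eta$.

Let $(a_v,\alpha,\beta)$ represent $y_\eta$. Fix a smooth increasing function $\varphi$ with $\varphi(t)=0$ for $t\le0$ and $\varphi(t)=t$ for $t\ge1$. Start from the flat connection $D_v+c(\eta a_v,\eta^2\beta_h(0))$, and on the end $h$ apply the gauge transformation $\gamma_h(\epsilon\varphi(t))$, with $\gamma_h$ as in §2.3. On a tame end the result is the pull-back of (2.3.2) by $(t,\theta)\mapsto(\varphi(t),\theta)$. On a wild end it is the prescribed model plus a rapidly decreasing term.

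These connections glue in the middle of each neck to a flat connection $D=D(y)$ on $X_\epsilon$. Its gauge class depends only on the point of $U$.

### 4.2 An approximately harmonic metric

Fix $x_0>0$ smaller than every $\ell_e/2$. Let $\chi=\chi(\epsilon t)$ be a cut-off function equal to $1$ on the cores and for $\epsilon t\le x_0/2$, and to $0$ for $\epsilon t\ge x_0$. For small $\delta>0$ define a weight by $\mathsf w=1$ on the cores and
$$\mathsf w=e^{-\delta t}+\epsilon\,\mathbf 1_{\{\epsilon t\le x_0\}}$$
on the half-necks and legs. Then $\int\mathsf w\le C$.

**Lemma 4.2.1.** *There is a metric $H=H_v+O(\eta)$, equal to $1$ for $\epsilon t\ge x_0$, with $|\Theta(D,H)|\le C\eta^3\mathsf w$.*

*Proof.* Let $D^\circ$ be the connection on $X_v$ obtained from $D$ by freezing $\alpha_h,\beta_h$ at their values at $0$. Keep $(a_v,\alpha,\beta)$ fixed and expand in $\eta$. With $a=a_v$,
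$$e^{\eta f_a}\cdot D^\circ=D_v+\eta a+\eta^2b+O(\eta^3).$$
On each end, $b$ is the sum of $\alpha_h(0)dt$, a constant $\mathfrak l_h$-valued multiple of $d\theta$, and a decaying term. By (2.2.1) and $D_v^*a=0$, the tension with respect to $H_v$ is $\eta^2\phi+O(\eta^3)$, where $\phi$ decays and
$$\langle\phi,\zeta\rangle=\langle D_v^*b,\zeta\rangle+\tfrac12\langle[a,\zeta],a\rangle .$$
For Hermitian $\zeta\in\mathfrak g_v$ the first term integrates to $-2\pi\sum_h\langle\alpha_h(0),\zeta\rangle$. So (3.3.2) says exactly that $\phi\perp\mathfrak g_v$. Solve $D_v^*D_v\xi_2=\phi$ by Lemma 3.2.1(a), and let $H^\circ$ be the pull-back of $H_v$ by $e^{\eta^2\xi_2}e^{\eta f_a}$. Then $\Theta(D^\circ,H^\circ)$ vanishes through second order in $\eta$. Since $D-D^\circ=O(\epsilon^2)$ for $t\le1$, this proves the estimate in that region.

For $t\ge1$, the metric $H^\circ$ is the sum of a constant $H^\infty=1+O(\eta)$ in $\mathfrak l_h$ and a decaying term. Accordingly $\Theta(D^\circ,H^\circ)$ is the sum of a constant $O(\epsilon^2)$ and a term that decays together with its $\eta$-derivatives. On a wild end this holds because the unbounded coefficient $dQ$ acts only on rapidly decreasing entries. By Taylor's theorem the decaying term is $O(\eta^3e^{-\delta t})$.

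Unfreezing changes the connection by $O(\epsilon^2t)$. After decreasing $\delta$ we therefore get
$$\Theta(D,H^\circ)=\Theta(D^{\rm N},H^\infty)+O(\eta^3e^{-\delta t}),$$
where $D^{\rm N}$ is (2.3.2), or the model on a wild end.

Put $H=\chi H^\circ+(1-\chi)$. Where $\chi\ne1$ all decaying terms are exponentially small in $1/\epsilon$. So it remains to bound $\Theta(D^{\rm N},\chi H^\infty+1-\chi)$. This is $\epsilon^2$ times the error in the second Nahm equation for a metric that is $1+O(\eta)$ in $C^2$, as a function of $x=\epsilon t$. Hence it is $O(\eta\epsilon^2)$, and it vanishes for $x\ge x_0$. ∎

### 4.3 A Poincaré inequality

Let $X^1$ be the union of the cores and the collars $0\le t\le1$.

**Lemma 4.3.1.** *For small $\epsilon$, every Hermitian endomorphism $\zeta$ with $\int_{X^1}\operatorname{tr}\zeta=0$ satisfies*
$$\int_{X^1}|\zeta|^2\le\frac C\epsilon\int_{X_\epsilon}|D\zeta|^2 .$$

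*Proof.* Otherwise there is a sequence with $\epsilon\to0$, $y\to y_0$, $\int_{X^1}|\zeta|^2=1$ and $\int|D\zeta|^2=o(\epsilon)$. Since $|d|\zeta||\le|D\zeta|$, the $L^2$ norm of $\zeta$ over $\{t\le t_0\}$ is $O(1+t_0)$. A subsequence therefore converges on compact subsets of each $X_v$, weakly in $W^{1,2}$ and strongly in $L^2$. The limit $\zeta_v$ is Hermitian and parallel, so it has constant norm and lies in $\mathfrak g_v$. By the two normalizations, $(\zeta_v)$ is not a common scalar. We show that it annihilates $y_0$, which contradicts $[y_0]\in\mathcal N^{\rm reg}$.

On a neck or a tame leg, let $\bar\zeta(x)$ be the $\theta$-average of the $\mathfrak l_h$-component of $\zeta$ at $t=x/\epsilon$. By (2.3.2),
$$\int\big(|\bar\zeta'+[\alpha,\bar\zeta]|^2+|[\beta,\bar\zeta]|^2\big)dx\le\frac C\epsilon\int|D\zeta|^2\to0 .$$
The values of $\bar\zeta$ at $t=1$ tend to the $\zeta_v$. In the limit, $[\zeta_v,\beta_h(0)]=0$ for every $h$, and $\zeta_{v'}g_e=g_e\zeta_v$ along every edge.

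Next let $a'\in V_v$. The closed form $a'^\sharp$ vanishes on tame ends and is rapidly decreasing on a wild end, so $\Omega(D_v\zeta,a'^\sharp)=0$. On its support $D=D_v+\eta a_v^\sharp+O(\eta^2)$. Hence
$$\Omega([a_v^\sharp,\zeta],a'^\sharp)=\eta^{-1}\Omega(D\zeta,a'^\sharp)+O(\eta)\to0 .$$
In the limit $\Omega([a_v,\zeta_v],a')=0$ for all $a'$, so $[a_v,\zeta_v]=0$. ∎

### 4.4 The harmonic metric

**Proposition 4.4.1.** *For small $\epsilon$, the connection $D$ defines a point of $\mathcal M_\epsilon$ and has a harmonic metric $He^{2\xi}$ with $\sup|\xi|\le C\eta$.*

*Proof.* Write $\Theta=\Theta(D,H)$, so that $\int|\Theta|\le C\eta^3$. The integral of $\operatorname{tr}\Theta$ is a multiple of $\sum\operatorname{tr}\tau_j^{\mathbb R}$, which vanishes by (3.3.2). For the projection $\pi$ onto a non-zero proper subbundle, Lemma 4.3.1 applied to the trace-free part of $\pi$ gives $\int|D\pi|^2\ge c\eta^2$. So Theorem 2.2.2(b) applies. Add a constant to $\xi$ so that $\int_{X^1}\operatorname{tr}\xi=0$, and put $S=\sup|\xi|$.

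Let $D_\sigma=e^{\sigma\xi}\cdot D$. By (2.2.1),
$$\frac d{d\sigma}\langle\Theta(D_\sigma,H),\xi\rangle=-\langle D_\sigma^*D_\sigma\xi,\xi\rangle=\tfrac12\Delta|\xi|^2-|D_\sigma\xi|^2 .$$
Since $\Theta(D_1,H)=0$ and $D_\sigma\xi=\operatorname{Ad}(e^{\sigma\xi})D\xi$, we obtain
$$\tfrac12\Delta|\xi|^2=\int_0^1|\operatorname{Ad}(e^{\sigma\xi})D\xi|^2d\sigma-\langle\Theta,\xi\rangle .\tag{4.4.2}$$
The integral on the right is at least $|D\xi|^2/(1+4S)$. Integrate (4.4.2) against cut-off functions that vary over a length $R$ on the legs. Their Laplacians have $L^1$ norm $O(1/R)$, so the left side disappears as $R\to\infty$. Thus $\int|D\xi|^2\le C\eta^3S(1+S)$, and Lemma 4.3.1 gives
$$\int_{X^1}|\xi|^2\le C\eta S(1+S).\tag{4.4.3}$$

Since $|D_\sigma\xi|\ge|d|\xi||$, formula (4.4.2) also gives $\Delta|\xi|\ge-C\eta^3\mathsf w$ weakly. By the mean value inequality, $|\xi|\le C\|\xi\|_{L^2(X^1)}+C\eta^3$ on the cores. On each half-neck or leg put
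$$\psi(t)=\int\min(t,t_1)\,\mathsf w(t_1)\,dt_1 .$$
Then $\psi''=-\mathsf w$, $\psi(0)=0$ and $\psi\le C/\epsilon$, and $\psi'=0$ in the middle of each neck. Apply the maximum principle to the bounded subharmonic function $|\xi|-C\eta^3\psi$ on each neck and leg. With (4.4.3) we get
$$S\le C\eta+C\sqrt{\eta S(1+S)} .$$
For small $\eta$ this implies $S\le C\eta$. ∎

### 4.5 Proof of Theorem 1.3.1

Define $f_\epsilon([y])=[D(y)]$. This map is smooth. It is holomorphic for $J_\eta$, because $D$ depends holomorphically on $(a_v,\alpha,\beta)$.

**The upper bound.** Take a unit tangent vector to $U$, lift it horizontally, and push it forward by $y\mapsto y_\eta$. Represent the result by $(\dot a_v,\dot\alpha,\dot\beta)$ with horizontal Nahm components. Its norm in $\mathcal P$ is $1+O(\eta)$. By Lemma 4.1.1(b), the corresponding variation of $D$ satisfies
$$\dot D-\eta\sum_vD(\chi f_{\dot a_v})=\eta\sum_v\chi\dot a_v+\epsilon\big(\dot\alpha(\epsilon t)dt+\dot\beta(\epsilon t)d\theta\big)+E ,$$
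where the middle term is present on the ends. The error $E$ is $O(\eta^2)$ on the cores and $O(\eta^2e^{-\delta t})+O(\eta\epsilon)\mathbf 1_{\{\epsilon t\le x_0\}}$ on the ends. So $\|E\|=O(\eta^2)$. The pairing of the two main terms is $O(\eta^3)$, since $\dot a_v$ decays. By Proposition 4.4.1, passing to the harmonic metric changes norms by a factor $1+O(\eta)$. Therefore
$$\epsilon^{-1}f_\epsilon^*\mathsf g_\epsilon\le(1+C\eta)\mathsf g,\qquad\epsilon^{-1}f_\epsilon^*\Omega_\epsilon=\Omega+O(\eta).\tag{4.5.1}$$

**The lower bound.** Write $|\cdot|_\epsilon$ for the seminorm of $\epsilon^{-1}f_\epsilon^*\mathsf g_\epsilon$. Given a unit vector $v$, choose a unit vector $w$ with $|\Omega(v,w)|=1$. By (2.1.1) on $\mathcal M_\epsilon$ and (4.5.1),
$$1-C\eta\le|v|_\epsilon|w|_\epsilon\le(1+C\eta)|v|_\epsilon .$$
This proves the $C^0$ estimate. By (3.3.4), $f_\epsilon$ is a local diffeomorphism.

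**Smooth convergence.** Choose local $J_\eta$-holomorphic coordinates depending smoothly on $\eta$. In these coordinates the metrics $\epsilon^{-1}f^*_\epsilon\mathsf g_\epsilon$ are Ricci-flat, Kähler, and uniformly equivalent to the Euclidean metric. Such metrics satisfy interior bounds on all derivatives [ShW], so they converge in $C^\infty$. The forms in (4.5.1) are holomorphic, so they do too.

**Injectivity.** Suppose $f_\epsilon([y])=f_\epsilon([y'])$. Then an isomorphism $\gamma$ from $D(y)$ to $D(y')$ preserves the harmonic metrics. By Proposition 4.4.1 it is unitary up to $O(\eta)$. Let $p,p'$ be the arguments of $c$ at a vertex $v$. We claim that on the core $\gamma$ is an element $\gamma_v\in G_v$ with $\gamma_vp=p'$.

At a tame vertex $D_v\gamma=\gamma c(p)-c(p')\gamma=O(\eta)$. So the $L^2$ projection $\gamma_v$ of $\gamma$ to $\mathfrak g_v$ is close to $K_v$. We can write $\gamma=(1+\gamma_1)\gamma_v$ with $\gamma_1\perp\mathfrak g_v$. The holomorphic family $c$ is equivariant under $\gamma_v$. With $\dot p=\gamma_vp-p'$ we obtain, on the core,
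$$\|D_v\gamma_1-dc|_0(\dot p)\|_{L^2}\le C\eta\big(|\dot p|+\|\gamma_1\|_{L^2}\big).$$
The linear map of $(\dot p,\gamma_1)$ on the left has closed range, for $\gamma_1\in W^{1,2}$. It is also injective. Indeed, suppose $dc|_0(\dot a,\dot b)$ is exact. The $\mathfrak l_h$-components of its boundary periods give $\dot b=0$, and pairing with the forms $a'^\sharp$ then gives $\dot a=0$. So for small $\eta$ the inequality forces $\dot p=0$ and $\gamma_1=0$.

At a wild vertex $\gamma$ gives a holomorphic isomorphism between two connections (4.1.2) on $\mathbb C^*$. It grows at most like $|u|^{\pm C\epsilon}$ at the two ends, so it is constant. It commutes with the leading coefficient of $Q$, so it lies in $T$. The claim follows by equivariance.

Parallel transport across the neck $e$ is $g_e$, so $\gamma_{v'}g_e=g'_e\gamma_v$. Thus $y_\eta$ and $y'_\eta$ lie in one orbit of $\prod G_v$. Both are zeros of the real moment map, so they lie in one $K$-orbit. Hence $[y]=[y']$.

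Finally, if $\mathcal N=\mathcal N^{\rm reg}$ then $\mathcal N$ is complete, because $\mathcal P$ is. Exhausting it by sets $U$ gives the pointed convergence. ∎

### 4.6 The corollaries

*Proof of Corollary 1.3.2.* Take a central tame vertex of genus zero with the trivial connection. Give it $k$ legs with orbits $\mathcal O_j$. Join it by edges of length $\ell_i$ to wild vertices with polynomials $Q_i$ and $\tau^{\mathbb C}=C^i_1$. Then $X_\epsilon$ is a punctured sphere. Since $u=e^{-\ell_i/\epsilon}/z$ on the $i$th neck, the irregular types are as stated.

At the centre $K_v=\mathrm U(n)$ and $V_v=0$. At the $i$th wild vertex $K_v=\mathrm U(1)^n$, and $V_v$ contains each root $r_i-1$ times by Lemma 3.2.1(c). A quaternionic unitary representation of a torus is determined by its weights, so $V_v\cong V_i$. Hence $\mathcal N$ is the quotient (1.1.1). Its real parameters are the $\tau^{\mathbb R}_j$; a scalar parameter for $\mathrm U(n)$ can be moved to a leg by adding a scalar to $\alpha$ on one edge. Genericity gives $\mathcal N=\mathcal N^{\rm reg}$. ∎

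*Proof of Corollary 1.3.3.* Take one tame vertex of genus $p-1$, with a loop of length $1$ and a leg with $\tau=0$. Choose a unitary local system with trivial monodromy at the ends of the loop and scalar monodromy $e^{2\pi id/n}$ at the leg, where $d$ is the degree. It is irreducible, so $K=\mathrm U(1)$ acts trivially and $\mathcal N=V_v\times T^*G$. The spaces $\mathcal M_\epsilon$ are Hitchin's, with $q=e^{-1/\epsilon}$. The limit is complete and not aspherical, hence not flat. This gives the curvature bound. ∎

*Remark 4.6.1.* Let $\varrho$ be an irreducible local system on the fixed topological surface. Suppose it is semisimple on each $X_v$ and on each end. Use its restrictions as the vertex data, with all $\tau_j=0$. Then $\varrho$ corresponds to a point of $\mathcal P$ with $a_v=0$ and $\beta=0$, whose coordinates $g_e$ are the gluing maps.

Its stabilizer is scalar. Its orbit is closed by the Hilbert–Mumford criterion, since a one-parameter subgroup with a limit filters $\varrho$ by local subsystems. So the proper function $\sum\ell_e^{-1}|\log g_e^*g_e|^2$ has a minimum on the orbit, and there (3.3.2) holds. At that point $y_\eta=y$, and $f_\epsilon([y])=\varrho$ for all $\epsilon$.

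## 5 Volume growth of open de Rham spaces

Write $M=\mathcal M^*$, and take all $\tau^{\mathbb R}_j=0$. As a variety $M=Z/\mathbf G$, where $\mathbf G=G\times T^s$ and $Z\subset\mathcal P$ consists of the tuples $(A_j;g_i,\beta_i,a_i)$ with
$$\sum A_j+\sum\beta_i=0,\qquad\operatorname{diag}\tilde\beta_i=C^i_1+\nu(a_i).\tag{5.0.1}$$
Here $\beta_i=\operatorname{Res}Y^i$, $\tilde\beta_i=g_i\beta_ig_i^{-1}$, and $\nu$ is the quadratic moment map of $V_i$. The Riemannian volume is a constant multiple of $|\Omega^N|^2$.

For $R\ge1$, let $Z(R)\subset Z$ be the set where
$$|A_j|,\ |\beta_i|,\ |\tilde\beta_i|,\ \|a_i\|^2\le R^2,\qquad|g_i^{\pm1}|\le e^R,$$
and all eigenvalues of the $\beta_i$ have modulus at most $R$. Let $M(R)$ be its image in $M$.

### 5.1 Distance and Kähler potential

**Lemma 5.1.1.** (a) *$B(o,R)\subset M(CR)$.* (b) *The metric has a Kähler potential $\rho\ge0$ with $\rho\le CR^2$ on $M(R)$.*

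*Proof.* (a) The norms $\|a_i\|$, and the $L^2$ norms of $\alpha^+$ and $\beta$ on the edges, are invariant Lipschitz functions on $\mathcal P$. The last two bound $\log|g_i^{\pm1}|$ and the eigenvalues of $\beta_i$.

By Nahm's equations $|\alpha^+|^2+|\beta|^2$ is convex in $x$. So on an edge or leg it is largest at an endpoint. Let $\mathsf m$ be $1$ plus the square root of this maximum. The endpoint values are moment maps, so their gradients have the length of the corresponding Killing fields. That length is at most the $L^2$ norm of $(\zeta'+[\alpha,\zeta],[\beta,\zeta])$, for any $\zeta$ with the given endpoint values. In the gauge $\alpha=\alpha^+$, cut $\zeta$ off linearly over a length $c/\mathsf m$. This gives $|\nabla\mathsf m|\le C\sqrt{\mathsf m}$. So $\sqrt{\mathsf m}$ is Lipschitz, which proves (a).

(b) As in [DS] and [May], consider
$$\mathcal E=\sum\|a_i\|^2+\sum_{\text{edges}}\int\big(2|\alpha^+|^2+|\beta|^2\big)+\sum_{\text{legs}}\int\big(2|\alpha^+|^2+|\beta|^2-|\tau_j^{\mathbb C}|^2\big).$$
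This functional is invariant under unitary gauge transformations, and differs from the flat squared norm by a pluriharmonic function. It is convex along Hermitian one-parameter groups of gauge transformations. Its critical points on complex gauge orbits are the solutions of the real equations; there is no boundary term at infinity because $\tau^{\mathbb R}=0$.

Hence $\mathcal E$ descends to a Kähler potential $\rho$, equal to the minimum of $\mathcal E$ on the complex orbit. It is non-negative by Schur's inequality. It is proper on $\mathcal P$, so every $\mathbf G$-orbit in $Z$ contains a solution.

It remains to give test configurations. If $|\beta|\le R^2$, make $\beta$ upper triangular by a unitary change of basis, and apply
$$\gamma(x)=\operatorname{diag}\big((1+R^2x),(1+R^2x)^2,\dots,(1+R^2x)^n\big).$$
Both $\alpha$ and the strictly triangular part of $\beta(x)$ are then $O(R^2/(1+R^2x))$. The contribution to $\mathcal E$ on a bounded interval is $O(R^2)$. On a leg, $\beta(1)$ lies in a fixed compact subset of $\mathcal O_j$, and we continue at bounded cost.

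On an edge we do this from both ends, over a third of the interval each. We reach two Hermitian metrics $\gamma^*\gamma$ at distance $O(R)$ in $G/\mathrm U(n)$. In both of them $\beta_i$ has norm $O(R)$. The squared norm of $\beta_i$ is convex along the geodesic joining them, so this geodesic also contributes $O(R^2)$. ∎

### 5.2 Coordinates

On a dense open subset of $M$ the Jordan types of the $\beta_i$ are constant. Let $\widetilde M$ be a connected component of the finite cover on which their distinct eigenvalues are labelled. Let $\widetilde Z$ be the corresponding cover of the part of $Z$ over this subset.

An eigenvalue of $\beta_i$ with spectral projector $P$ defines an action of $\mathbb C^*$ by $g_i\mapsto g_i(1+(u-1)P)$. Its Hamiltonian is a non-zero multiple of that eigenvalue; compare Knop [Kn]. These actions commute. The image of the moment map of a torus is dense in an affine subspace. So the tuples of eigenvalues are dense in an affine space $\mathfrak a$, of dimension $\kappa$.

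Choose eigenvalues $\lambda_1,\dots,\lambda_\kappa$ that are coordinates on $\mathfrak a$. The corresponding torus $(\mathbb C^*)^\kappa$, with generators $\partial_1,\dots,\partial_\kappa$, acts with finite generic stabilizer.

Order the linear factors of the minimal polynomial of each of $A_j,\beta_i,\tilde\beta_i$, using the same order for $\beta_i$ and $\tilde\beta_i$. The kernels of the partial products form a flag. The matrix preserves this flag and is scalar on its graded pieces. Among matrices with these two properties, it is an open condition that the flag is again the flag of kernels, and this condition determines the Jordan type.

Cover each flag variety by finitely many bounded charts $q\mapsto k(q)F^0$. Here $k(q)$ is a permutation matrix times a block lower unipotent matrix with entries $q$. For a matrix $X$ as above define $p$ by
$$\sum p\,dq=\mp\operatorname{tr}(X\,dk\,k^{-1}),$$
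with the lower sign for $X=\tilde\beta_i$. Then $|p|\le C|X|$. For fixed $q$, the matrix $X$ is a linear function of $p$ and its eigenvalues. Also split each $V_i$ into two $T$-stable Lagrangians, with dual coordinates $q$ and $p$.

On $\mathcal O_j$ and $V_i$ we have $\Omega=\sum dp\wedge dq$. On $T^*G$ write $g=\tilde kbk^{-1}$, where $b$ is block upper triangular with diagonal blocks $b_l$. The Liouville form becomes
$$\operatorname{tr}(\beta g^{-1}dg)=\sum p\,dq+\sum_l\lambda^{(l)}\,d\log\det b_l,$$
where $\lambda^{(l)}$ is the scalar on the $l$th graded piece. Hence $\Omega\equiv\sum dp\wedge dq$ on $\widetilde Z$, modulo the $d\lambda_a$. Contracting, we find a constant $c\neq0$ with
$$\iota_{\partial_1}\cdots\iota_{\partial_\kappa}\Omega^N=c\;d\lambda_1\wedge\dots\wedge d\lambda_\kappa\wedge\Big(\sum dp\wedge dq\Big)^{N-\kappa}.\tag{5.2.1}$$

### 5.3 The upper bound

**Proposition 5.3.1.** $\operatorname{vol}M(R)\le CR^{4N-\kappa}$.

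*Proof.* There are non-zero rational functions $\phi_a$ on $\widetilde M$, and an integer $d\ge1$, with $\phi_a(u\cdot y)=u_a^d\phi_a(y)$ for $u\in(\mathbb C^*)^\kappa$. By (5.2.1),
$$\Omega^N=c'\bigwedge_a(d\lambda_a\wedge d\log\phi_a)\wedge\Big(\sum dp\wedge dq\Big)^{N-\kappa}.\tag{5.3.2}$$

Embed $M$ as a closed subvariety of an affine space. Then $|y|\le e^{CR}$ on $M(R)$. By resolution of singularities,
$$\int_{\widetilde M}(|\phi_a|^\delta+|\phi_a|^{-\delta})(1+|y|)^{-L}|\Omega^N|^2<\infty$$
for small $\delta$ and large $L$. So, after discarding a set of bounded volume, we may assume $|\log|\phi_a||\le C'R$ over $M(R)$.

Over the remaining set choose a semialgebraic section of $\widetilde Z\to\widetilde M$ with values above $Z(R)$. Its complexity is independent of $R$, because we may treat $R$ and its exponentials as separate parameters. Cut it into finitely many smooth pieces, each lying in one chart.

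Expand $|\Omega^N|^2$ using (5.3.2). Each term is a wedge product of differentials of $\log|\phi_a|$, $\arg\phi_a$, and real and imaginary parts of $\lambda_a,p,q$. The finite fibres of the corresponding coordinate map have bounded cardinality, by semialgebraicity. So the integral of the absolute value of the term is at most a constant times the product of the ranges of its coordinates.

Each of the $2(N-\kappa)$ pairs $dp\wedge dq$ contributes $O(R^2)$. Each $\lambda_a$ contributes $O(R^2)$, and each $\phi_a$ contributes $O(R)$. The total is $O(R^{4(N-\kappa)+3\kappa})$. ∎

### 5.4 The lower bound

**Lemma 5.4.1.** *There are a polydisc $\mathbb D\subset\mathbb C^{2N}$ and maps $F_t:\mathbb D\to M(C|t|)$, for $|t|\ge t_0$, jointly holomorphic in $t$ and the point. The form $F_t^*\Omega^N$ is $t^{2N}$ times a fixed non-zero constant form, and the fibres of $F_t$ have at most $C|t|^\kappa$ points.*

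*Proof.* The coordinates $q$ live on a product of flag varieties and vector spaces, on which $\mathbf G$ acts. Let $W$ be the closure of the image of $\widetilde Z$ there. For fixed $q$, the equations (5.0.1) are jointly linear in $p$, the eigenvalues of the $\beta_i$, and the constants. By the constants we mean the $C^i_1$ and the eigenvalues of the $\mathcal O_j$. When eigenvalues and constants vanish, the equations say that $p$ is conormal to the orbit $\mathbf Gq$.

So the equations are solvable for $p$ exactly when their inhomogeneous term vanishes on the Lie algebra of the stabilizer of $q$. On that Lie algebra this term is a linear combination of differentials of characters: the determinants on the graded pieces, and the characters of $T^s$. The image of the Lie algebra under these differentials is a rational subspace depending constructibly on $q$. It is therefore constant on a dense open subset of $W$. Hence, for generic $q\in W$, the equations are solvable for every tuple of eigenvalues in $\mathfrak a$.

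The form (5.2.1) is non-zero on $\widetilde M$. So it remains non-zero when $q$ is restricted to a generic slice to the orbits in $W$. Such a slice thus has dimension at least $N-\kappa$.

Fix a generic point of $\widetilde Z$, with coordinates $(q^0,p^0,\lambda^0)$. Choose a smooth subvariety $W'\subset W$ of dimension $N-\kappa$ through $q^0$, whose tangent space meets that of the orbit trivially. Write $\mathfrak a=\lambda^0+\mathfrak a_0$. We can choose a solution $\mathsf p(q,\pi,\lambda,c)$, rational in $q\in W'$ and linear in $(\pi,\lambda,c)\in T_q^*W'\times\mathfrak a_0\times\mathbb C$, such that:

- it solves (5.0.1) with eigenvalues $c\lambda^0+\lambda$ and with the constants multiplied by $c$;
- it restricts to $\pi$ on $T_qW'$;
- it equals $p^0$ at $(q^0,p^0|_{TW'},0,1)$.

For $w=(q,\pi,\lambda)$, take the solution $\mathsf p(q,\pi,t^{-1}\lambda,t^{-2})$. Multiply all its matrices by $t^2$ and all the $a_i$ by $t$. The result solves (5.0.1) with the original constants and with eigenvalues $\lambda^0+t\lambda$.

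For generic $(t,w)$ the matrices $\beta_i$ and $\tilde\beta_i$ have the generic Jordan type, since they do at our base point. So they are conjugate by some $g_i$ that is rational in $(t,w)$. This defines a rational map $y_t(w)$ to $\widetilde Z$.

Restrict $w$ to a small generic polydisc, so that no leading coefficient in $t$ of a denominator vanishes. For large $|t|$ the map is then regular, and $g_i^{\pm1}$ and the spectral projectors grow polynomially in $t$. The matrices are $O(|t|^2)$, while the $a_i$ and the eigenvalues are $O(|t|)$. For $z$ in the unit polydisc of $\mathbb C^\kappa$, put
$$F_t(w,z)=(e^{tz_1},\dots,e^{tz_\kappa})\cdot y_t(w)\in M(C|t|).$$
We have $y_t^*\sum dp\wedge dq=t^2\sum d\pi\wedge dq$. So (5.2.1) gives the factor $t^\kappa\cdot t^\kappa\cdot t^{2(N-\kappa)}$ in $F_t^*\Omega^N$.

In particular, $(w,u)\mapsto u\cdot y_t(w)$ is étale. It is algebraic of bounded degree, so its fibres have bounded cardinality. Finally, $z\mapsto e^{tz}$ is at most $C|t|^\kappa$ to one. ∎

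### 5.5 Proof of Theorem 1.3.4

The upper bound follows from Lemma 5.1.1(a) and Proposition 5.3.1.

For the lower bound, write $t=e^\omega$ and regard $F$ as a holomorphic map of $(\omega,w,z)$. For large integers $j$ let
$$B_j=\{|\operatorname{Re}\omega-j|<1,\ |\operatorname{Im}\omega|<1\}\times\tfrac12\mathbb D .$$
By Lemma 5.1.1(b), $0\le\rho\circ F\le Ce^{2j}$ on a neighbourhood of $B_j$ of fixed size. The Laplacian of $\rho\circ F$ is a positive multiple of $|dF|^2$. Integrating it against a cut-off function, as in the Chern–Levine–Nirenberg inequality, gives
$$\int_{B_j}|dF|^2\le Ce^{2j}.$$
The function $\operatorname{dist}(o,F)$ has gradient at most $|dF|$. By the Poincaré inequality, its means over the overlapping boxes $B_{j-1}$ and $B_j$ differ by at most $Ce^j$. Summing over $j$, its mean over $B_j$ is at most $Ce^j$.

Hence, for some $t$ with $|t|$ comparable to $e^j$, the map $F_t$ sends a subset of $\frac12\mathbb D$ of at least half its measure into $B(o,2Ce^j)$. By Lemma 5.4.1 the image has volume at least $c|t|^{4N}/|t|^\kappa$. This proves the lower bound.

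It remains to compute $\kappa$. The traces of the $\beta_i$ are fixed, so $\kappa\le s(n-1)$. By Fillmore's theorem [Fi], a non-scalar matrix is conjugate to one with any prescribed diagonal of the same trace. So the second equation in (5.0.1) can be solved, with $a_i=0$, for every non-scalar $\beta_i$ of the right trace. Only the first equation restricts generic spectra.

If $s\ge2$ and $k+s\ge3$, prescribe generic spectra of the right traces. Choose the $A_j$ and $\beta_3,\dots,\beta_s$ with non-scalar sum $-X$. Conjugate $X$ so that its diagonal is the sum of the spectra prescribed for $\beta_1$ and $\beta_2$. Then split it into an upper and a lower triangular matrix with these diagonals. Thus $\kappa=s(n-1)$.

If $(k,s)=(0,2)$, then $\beta_2=-\beta_1$, so $\kappa=n-1$.

If $s=1$, then $\beta_1=-\sum A_j$. Its spectrum is constant for $k\le1$. For $k\ge2$, fix a non-scalar sum $A_2+\dots+A_k$. Then $\operatorname{tr}\beta_1^2$ is not constant as $A_1$ varies, because the affine span of $\mathcal O_1$ is a translate of $\mathfrak{sl}_n$. ∎
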